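\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Complete Alexandrov immersed surfaces of constant mean curvature in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a complete, mean convex, Alexandrov immersed surface of constant mean curvature in $S^3$ is rotationally symmetric if its fundamental group is abelian. Minimal surfaces are included, and nothing is assumed about the curvature, the conformal type, or the Hopf differential. For surfaces of arbitrary topology, we show that every annular end is asymptotically of Delaunay type.
\end{abstract}
\maketitle

\section{Introduction}

After proving Lawson's conjecture in \cite{Brendle1}, Brendle \cite{Brendle2} showed that Alexandrov immersed minimal tori in $S^3$ are rotationally symmetric, and that the same is true of mean convex Alexandrov immersed tori of constant mean curvature. The purpose of this paper is to remove the compactness assumption from these results.

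Let $\Sigma$ be a connected surface. We call $F: \Sigma \to S^3$ a \emph{complete Alexandrov immersion} if $\Sigma$ is the boundary of a connected three-manifold $N$ and $F$ extends to an immersion $\bar{F}: N \to S^3$ whose induced metric makes $N$ a complete metric space. The mean curvature $H$ is the average of the principal curvatures, with the sign chosen so that $H \geq 0$ when $N$ is mean convex.

\begin{theorem}
\label{main}
Let $F: \Sigma \to S^3$ be a complete Alexandrov immersion with constant mean curvature $H \geq 0$. If $\pi_1(\Sigma)$ is abelian, then $F$ is invariant under the rotations about a great circle. More precisely, $F$ is a round sphere, a rotationally symmetric torus, or a Delaunay cylinder. In particular, $\Sigma$ cannot be homeomorphic to a plane.
\end{theorem}

The Delaunay cylinders are defined in Section \ref{proof.main}. For each $H$ they form a one-parameter family, and all of them are complete Alexandrov immersions.

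The torus case of Theorem \ref{main} is the content of \cite{Brendle2}; embedded tori with $H>0$ were treated by Andrews and Li \cite{Andrews-Li}. The strongest earlier result known to us is due to Hauswirth, Kilian, and Schmidt \cite{HKS1}. Using integrable systems, they proved rotational symmetry for cylinders of \emph{finite type}. This hypothesis means that $\Sigma$ is conformally equivalent to $\mathbb{C}/2\pi i\mathbb{Z}$, that the Hopf differential is constant, and that the curvature is bounded. Theorem \ref{main} dispenses with all three conditions.

The method also applies to a single end of a surface of any topological type. By an annular end we mean a closed subset of $\Sigma$ which is diffeomorphic to $[0,\infty) \times S^1$.

\begin{theorem}
\label{ends}
Let $F: \Sigma \to S^3$ be a complete Alexandrov immersion with constant mean curvature $H \geq 0$.
\begin{itemize}
\item[(i)] Every annular end is conformally equivalent to $[0,\infty) \times \mathbb{R}/2\pi\mathbb{Z}$. For each such end there is a number $\tau>0$ such that, for every sequence $t_n \to \infty$, a subsequence of the maps $F(t+t_n,\theta)$ converges in $C^\infty_{loc}$ to a Delaunay cylinder with parameter $\tau$.
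\item[(ii)] Suppose that $\Sigma$ has finite genus $\mathfrak{g}$ and a finite number $\ell \geq 1$ of ends. Then $\ell \geq 2$. Moreover, $\Sigma$ has bounded curvature, linear area growth, and exactly $4\mathfrak{g}-4+2\ell$ umbilic points, counted with multiplicity.
\end{itemize}
\end{theorem}

Theorems \ref{main} and \ref{ends} are spherical counterparts of results of Meeks \cite{Meeks} and of Korevaar, Kusner, and Solomon \cite{KKS} on properly embedded surfaces in $\mathbb{R}^3$ (see also \cite{Meeks-Tinaglia}). Those results rest on Alexandrov reflection, which is not available here. Unlike \cite{KKS}, we do not obtain a rate of convergence in (i).

The proof of Theorem \ref{main} has three steps. We first derive a family of differential inequalities for the curvature of the largest inscribed ball. This is a variant of the two-point calculation in \cite{Brendle1} and \cite{Andrews-Li}, which has its origin in \cite{Andrews}. The viscosity formulation and the use of the gradient terms follow \cite{ALM} and \cite{Brendle3}, and the inscribed radius of Alexandrov immersions was studied in \cite{HKS2}. Next, we combine these inequalities with Zalcman's rescaling argument \cite{Zalcman} to bound the gradient of $F$ in every conformal chart. Finally, we determine the conformal type of an annular end. For this we use Gromov's $\mu$-bubbles, in the free boundary form of Chodosh and Li \cite{Chodosh-Li}, and an idea of Lehto and Virtanen \cite{Lehto-Virtanen} from the theory of normal functions. Theorem \ref{ends} is proved in Section \ref{proof.ends}.

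\section{Proof of Theorem \ref{main}}
\label{proof.main}

Let $\nu$ be the outward unit normal and let $h = \langle d\nu,dF \rangle$ be the second fundamental form. We write the principal curvatures as $\lambda_1 = H+\lambda$ and $\lambda_2 = H-\lambda$ with $\lambda \geq 0$, so that the Gauss curvature is $K = 1+H^2-\lambda^2$. Let $z=t+i\theta$ be a conformal coordinate, oriented so that $(F,\nu,F_t,F_\theta)$ is a positive basis of $\mathbb{R}^4$. We write the metric as $e^{2\omega} |dz|^2$ and put $|dF| = e^\omega$. The Hopf differential $Q \, dz^2$, where
\[Q = -2 \, h(\partial_z,\partial_z) = 2 \, \langle F_{zz},\nu \rangle,\]
is holomorphic, and $|Q| = \lambda e^{2\omega}$. Hence $\Delta \log \lambda = 2K$ wherever $\lambda>0$. If $\Sigma$ is not a sphere, then $Q$ does not vanish on any open set, for otherwise $\Sigma$ would be complete with $K \geq 1$. With $\nabla_0$ and $\Delta_0$ denoting the flat operators, we have
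\begin{align}
\Delta_0 F &= -|\nabla_0 F|^2 \, F - 2H \, F_t \times F_\theta, \label{system} \\
\Delta_0 \omega &= |Q|^2 e^{-2\omega} - (1+H^2) \, e^{2\omega}, \label{gauss}
\end{align}
where $\times$ is the cross product in $T_F S^3$.

Let $\mathcal{C} = \mathbb{C}/2\pi i\mathbb{Z}$. A \emph{Delaunay cylinder with parameter $\tau>0$} is a conformal immersion $F: \mathcal{C} \to S^3$ with mean curvature $H$ such that $Q = \tau$ and $F(t,\theta) = e^{\theta R} F(t,0)$, where $R \in \mathfrak{so}(4)$ has eigenvalues $i,-i,0,0$. \\

\textbf{Step 1: Inscribed balls.} For $x \in \Sigma$, let $\gamma_x$ be the inward normal geodesic in $N$, and put
\[r(x) = \sup \{s: d_N(\gamma_x(s),\Sigma) = s\}, \qquad c(x) = \gamma_x(r(x)).\]
We use the following standard facts about the cut locus of the boundary (see \cite{Sakurai}, Section 3). The function $r$ is positive and continuous, and it does not exceed the focal distance $\operatorname{arccot} \lambda_1 \leq \frac{\pi}{2}$. For $s<r(x)$, the only point of $\Sigma$ nearest to $\gamma_x(s)$ is $x$. If $r(x)$ is less than the focal distance, then $c(x)$ has a second nearest point in $\Sigma$.

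Let $B(x) \subset N$ be the closed ball of radius $r(x)$ about $c(x)$. By completeness, $B(x)$ is the image of a closed ball under the exponential map at $c(x)$. Since balls of radius at most $\frac{\pi}{2}$ in $S^3$ are convex, $\bar{F}$ maps $B(x)$ onto such a ball and preserves distances on $B(x)$. In particular:
\begin{equation}
\label{lifting}
\parbox{0.8\textwidth}{A connected subset of $N$ which meets $B(x)$, and whose image lies in the interior of $\bar{F}(B(x))$, is contained in $B(x)$.}
\end{equation}
We define $w = \cot r - H$. Then $w \geq \lambda$.

Consider any immersed surface in $S^3$ with constant mean curvature $H$, and let $W>\lambda$ be a smooth function defined near a point $x$. We put $k = H+W$ and $m_i = k-\lambda_i$, and
\[P_i = W_{ii} - \frac{2W_i^2}{m_i} + \sum_{j=1}^2 \frac{h_{iij} W_j}{m_j} - m_i \, (1+k\lambda_i).\]
The subscripts on $W$ and $h$ refer to components and covariant derivatives in an orthonormal basis $\{e_1,e_2\}$ of principal directions at $x$. We call a finite, upper semicontinuous function $v \geq \lambda$ \emph{admissible} if the following holds: whenever a smooth function $W$ touches $v$ from above at a point where $v>\lambda$, we have at that point
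\begin{equation}
\label{key}
(1+s\lambda)^2 P_1 + (1-s\lambda)^2 P_2 + s^2 \lambda^2 \, W \Big ( 1+k^2+\sum_{i=1}^2 \frac{W_i^2}{m_i^2} \Big ) \geq 0
\end{equation}
for all $s \in \mathbb{R}$. Since $\sum_i h_{iij}=0$ and $m_i \leq W+\lambda$, the case $s=0$ gives
\begin{equation}
\label{trace}
\Delta W \geq \frac{2 \, |\nabla W|^2}{W+\lambda} + 2KW + 2H \, (W^2-\lambda^2).
\end{equation}
The left hand side of \eqref{key} is a contraction of tensors, because $1 \pm s\lambda$ and $m_i$ are the eigenvalues of $g+s\mathring{h}$ and $kg-h$. It therefore depends continuously on the data, also at umbilic points. By the usual stability of viscosity subsolutions (\cite{CIL}, Section 6), if immersions $F_n$ converge smoothly to an immersion $F_\infty$, and the functions $v_n$ are admissible for $F_n$ and locally uniformly bounded, then the upper limit $\limsup_{n \to \infty, \, z' \to z} v_n(z')$ is admissible for $F_\infty$.

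\begin{lemma}
\label{admissible}
The function $w$ is admissible.
\end{lemma}

\textbf{Proof.}
Suppose that $W$ touches $w$ from above at $\bar{x}$, and that $w(\bar{x})>\lambda(\bar{x})$. Then $B(\bar{x})$ contains a point $\bar{y} \in \Sigma \setminus \{\bar{x}\}$, and $F(\bar{y}) \neq F(\bar{x})$. The function
\[Z(x,y) = k(x) \, (1-\langle F(x),F(y) \rangle) + \langle \nu(x),F(y) \rangle\]
vanishes at $(\bar{x},\bar{y})$. As in \cite{Brendle2}, it is nonnegative nearby. Indeed, if $Z(x,y)<0$, then $F(y) = \bar{F}(\tilde{y})$ for a point $\tilde{y}$ with $d_N(c(x),\tilde{y})<r(x)$, so $\tilde{y} \notin \Sigma$. If $(x,y)$ is close to $(\bar{x},\bar{y})$, then both $y$ and $\tilde{y}$ are close to $\bar{y}$, contradicting the local injectivity of $\bar{F}$.

Put $\delta = 1-\langle F(\bar{x}),F(\bar{y}) \rangle>0$ and $p_i = \langle e_i,F(\bar{y}) \rangle$. The equations $Z=0$ and $\partial Z/\partial x_i=0$ read
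\[\langle \nu(\bar{x}),F(\bar{y}) \rangle = -k\delta, \qquad p_i = \frac{\delta \, W_i}{m_i}.\]
Since $|F(\bar{y})|=1$, it follows that
\begin{equation}
\label{delta}
\frac{2}{\delta} = 1+k^2+\sum_{i=1}^2 \frac{W_i^2}{m_i^2}.
\end{equation}
The ball $B(\bar{x})$ is tangent to $\Sigma$ at $\bar{y}$, so $\nu(\bar{y})-kF(\bar{y}) = \nu(\bar{x})-kF(\bar{x})$. Thus the reflection of $\mathbb{R}^4$ which interchanges $F(\bar{x})$ and $F(\bar{y})$ also interchanges the normals. It maps $\{e_1,e_2\}$ to the orthonormal basis
\[\tilde{e}_i = e_i + \frac{p_i}{\delta} \, (F(\bar{x})-F(\bar{y}))\]
of the tangent plane at $\bar{y}$. In the normal coordinates determined by these two bases, the Codazzi equations give
\begin{align*}
\frac{\partial^2 Z}{\partial x_i^2} &= \delta W_{ii} - 2W_i p_i + \sum_j h_{iij} \, p_j + m_i \, (1-\delta-k\lambda_i\delta) = \delta P_i + m_i, \\
\frac{\partial^2 Z}{\partial x_i \, \partial y_i} &= -W_i p_i - m_i \Big ( 1-\frac{p_i^2}{\delta} \Big ) = -m_i, \\
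\sum_i \frac{\partial^2 Z}{\partial y_i^2} &= 2k-2H = m_1+m_2
\end{align*}
at $(\bar{x},\bar{y})$. Let $b_1 = 1+s\lambda$ and $b_2 = 1-s\lambda$. We evaluate the Hessian of $Z$ on the vectors $(b_i e_i,\tilde{e}_i)$ and sum over $i$. The result is
\[\delta \sum_i b_i^2 P_i + \sum_i m_i \, (b_i-1)^2 \geq 0.\]
The second sum equals $2s^2\lambda^2 W$, so \eqref{key} follows from \eqref{delta}. \qed \\

\begin{lemma}
\label{bounds}
Let $\bar{\Omega}$ be a compact connected surface with nonempty smooth boundary. Let $F_n: \bar{\Omega} \to S^3$ be immersions with mean curvature $H$ which converge smoothly to an immersion $F_\infty$, and let $v_n$ be admissible for $F_n$. Suppose that the first Dirichlet eigenvalue of the Laplacian of $F_\infty$ is less than $1$. For each compact subset $\Omega'$ of the interior there is a constant $C$ such that, for large $n$:
\begin{itemize}
\item[(i)] $\sup_{\Omega'} v_n \leq C$;
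\item[(ii)] $\sup_{\Omega'} v_n \leq C \sup_\Omega \lambda^{(n)}$ if $F_\infty$ is totally umbilic.
\end{itemize}
Here $\lambda^{(n)}$ denotes the function $\lambda$ of $F_n$.
\end{lemma}

\textbf{Proof.}
Let $\psi=\psi_n$ be the positive first eigenfunction for $F_n$, with $\max \psi=1$, and let $\mu=\mu_n$ be its eigenvalue. These converge smoothly to the corresponding objects for $F_\infty$. Put $\varphi=\psi^2$. By the Hopf boundary lemma, there is a constant $c_0>0$ such that
\begin{equation}
\label{barrier}
\Delta \varphi + 2\varphi = 2 \, |\nabla \psi|^2 + 2(1-\mu) \, \psi^2 \geq c_0
\end{equation}
for large $n$.

(i) Suppose that $M = \max \, (H+v_n) \varphi$ is large. At a maximum point we can apply \eqref{key} with $k = M/\varphi \geq M$. We have $W_i = -k^2\varphi_i/M$ and $W_{ii} = -k^2\varphi_{ii}/M + 2W_i^2/k$. Therefore
\[P_i = -k^2 \Big ( \lambda_i + \frac{\varphi_{ii}+(1-\lambda_i^2) \, \varphi}{M} + O(M^{-2}) \Big ),\]
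uniformly in $n$. We choose $s = 2/k = 2\varphi/M$. The last term in \eqref{key} is then $k^2 \, (4\lambda^2\varphi/M + O(M^{-2}))$, and \eqref{key} becomes
\[2HM + \Delta \varphi + (2-2H^2+2\lambda^2) \, \varphi \leq O(M^{-1}).\]
Since $H \geq 0$, this contradicts \eqref{barrier} once $M$ exceeds a fixed constant.

(ii) Suppose that $M = \max v_n \psi^2$ is positive and is attained at a point where $v_n \geq 3\lambda^{(n)}$. For $W = M\psi^{-2}$, inequality \eqref{trace} gives
\[2\mu + 6 \, \frac{|\nabla \psi|^2}{\psi^2} = \frac{\Delta W}{W} \geq \frac{3}{2} \, \frac{|\nabla W|^2}{W^2} + 2K = 6 \, \frac{|\nabla \psi|^2}{\psi^2} + 2K.\]
This is false for large $n$, as $K \to 1+H^2$. Hence $M \leq 3 \sup_\Omega \lambda^{(n)}$. \qed \\

\textbf{Step 2: Limits of conformal charts.} Let $X$ be either $\mathbb{C}$ or $\mathcal{C}$. Consider holomorphic local diffeomorphisms $f_n: X_n \to \Sigma$, where the open sets $X_n$ exhaust $X$, and assume that the maps $F_n = F \circ f_n$ satisfy $|dF_n| \leq C_0$ for a fixed constant $C_0$. We write $w_n = w \circ f_n$, $c_n = c \circ f_n$, and $B_n(z) = B(f_n(z))$.

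By elliptic estimates for \eqref{system}, a subsequence of $F_n$ converges in $C^\infty_{loc}$ to a weakly conformal solution $F_\infty: X \to S^3$ of \eqref{system}, and each derivative of $F_\infty$ is bounded. We may assume that the Hopf differentials $Q_n$ converge to a holomorphic function $Q_\infty$. As $|Q_\infty| \leq 2 \, |\partial_z^2 F_\infty|$, this function is constant.

In the next three lemmas we assume that $F_\infty$ is not constant. Since $|\partial_{\bar{z}} \partial_z F_\infty| \leq C \, |\partial_z F_\infty|$, the zeros of $dF_\infty$ are isolated \cite{Hartman-Wintner}. Let $X'$ be their complement. On $X'$, the symbols $\nu,\omega,\lambda,\lambda_1$ refer to $F_\infty$, and
\[c_\infty = \frac{\lambda_1 F_\infty-\nu}{\sqrt{1+\lambda_1^2}}\]
denotes the first focal point.

\begin{lemma}
\label{centers}
Suppose that $w_n \to \lambda$ locally uniformly on $X'$. Let $\Gamma \subset X'$ be compact and connected.
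\begin{itemize}
\item[(i)] If $\operatorname{diam} c_\infty(\Gamma) < \min_\Gamma \operatorname{arccot} \lambda_1$ and $n$ is large, then $F_n(\Gamma)$ is disjoint from the interior of $\bar{F}(B_n(z))$ for every $z \in \Gamma$.
\item[(ii)] If $c_\infty$ is constant on $\Gamma$ and the maps $f_n$ are injective, then $F_\infty$ is injective on $\Gamma$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
We have $\bar{F} \circ c_n \to c_\infty$ and $r \circ f_n \to \operatorname{arccot} \lambda_1$. In both cases, \eqref{lifting} shows that $c_n(\Gamma) \subset B_n(z)$ for all $z \in \Gamma$ if $n$ is large.

(i) For $z,z' \in \Gamma$, the points $c_n(z)$ and $f_n(z')$ lie in $B_n(z')$. Hence the distance between their images is $d_N(c_n(z),f_n(z'))$, which is at least $r(f_n(z))$.

(ii) Suppose that $z,z' \in \Gamma$ and $F_\infty(z)=F_\infty(z')$. Let $r_\infty$ be the distance from this point to $c_\infty(z)$. Then $\nu(z)=\nu(z')$, and the radii of $B_n(z)$ and $B_n(z')$ both tend to $r_\infty$. Put $\Psi_n(y,s) = \gamma_{f_n(y)}(s)$, and let $U \times J$ be a small connected neighborhood of $(z,r_\infty/2)$. For large $n$ we have $s<r(f_n(y))$ on $U \times J$. By \eqref{lifting}, the ball $B_n(z)$ contains $\Psi_n(U \times J)$, and it also contains the segment from $c_n(z')$ to $q_n = \Psi_n(z',r_\infty/2)$.

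On $U \times J$, the maps $\bar{F} \circ \Psi_n$ converge smoothly to the local diffeomorphism $\cos s \, F_\infty - \sin s \, \nu$, whose value at $(z,r_\infty/2)$ is $\lim \bar{F}(q_n)$. Hence $\bar{F}(q_n) \in \bar{F}(\Psi_n(U \times J))$ for large $n$. As $\bar{F}$ is injective on $B_n(z)$, we obtain $q_n = \Psi_n(y_n,s_n)$ for some $(y_n,s_n) \in U \times J$. The point of $\Sigma$ nearest to $q_n$ is unique, so $f_n(z')=f_n(y_n)$. Thus $z' \in U$. Since $U$ can be taken arbitrarily small, $z'=z$. \qed \\

\begin{lemma}
\label{nonumbilic}
If $Q_\infty \neq 0$, then $F_\infty$ is a rotationally symmetric immersion. If, in addition, the maps $f_n$ are injective, then $X=\mathcal{C}$ and $F_\infty$ is a Delaunay cylinder.
\end{lemma}

\textbf{Proof.}
Until the last paragraph, we lift all maps to $\mathbb{C}$.

Suppose that $dF_\infty(z_0)=0$. Then $e^\omega \leq C \, |z-z_0|$, and \eqref{gauss} shows that $|z-z_0|^2 \, \Delta_0 \omega$ has a positive lower bound near $z_0$. Being bounded above, $\omega$ extends subharmonically across $z_0$. But the Laplacian of a subharmonic function has locally finite mass, a contradiction. So $F_\infty$ is an immersion. Every limit of translates of $F_\infty$ is nonconstant, since $2 \, |\partial_z^2 F_\infty| \geq |Q_\infty|$, and the same argument applies to it. Hence $\omega$ is bounded from below as well as from above.

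In particular, all Euclidean disks of some fixed radius have first eigenvalue less than $\frac{1}{2}$ in the metric of $F_\infty$. By Lemmas \ref{admissible} and \ref{bounds}, the functions $w_n$ are locally uniformly bounded, so their upper limit $w_\infty$ is admissible. Moreover, $w_\infty$ is bounded. Otherwise there would be points $a_n$ with $w_\infty(a_n) \to \infty$, and a convergent subsequence of the translates $F_\infty(\cdot+a_n)$ would violate Lemma \ref{bounds}(i).

Since $\Delta \log \lambda = 2K$, we can rewrite \eqref{trace} as
\begin{equation}
\label{log}
\Delta \log \frac{W}{\lambda} \geq \frac{W-\lambda}{W+\lambda} \, |\nabla \log W|^2 + 2H \, \frac{W^2-\lambda^2}{W}.
\end{equation}
Thus $u = \log(w_\infty/\lambda) \geq 0$ satisfies $\Delta u \geq 0$ in the viscosity sense where $u>0$. The same holds where $u=0$, because a test function has a local minimum there. So $u$ is a bounded subharmonic function on $\mathbb{C}$, and is therefore constant.

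Suppose that this constant is positive. Then $w_\infty$ is smooth, and we may take $W=w_\infty$. By \eqref{log}, $H=0$ and $\lambda$ is constant. Hence $K=0$, $\lambda=1$, and $k=W>1$ is constant. This gives $P_2=-P_1=k^2-1$, and \eqref{key} reads
\[-4s \, (k^2-1) + s^2 \, k \, (1+k^2) \geq 0.\]
This fails for small $s>0$. Therefore $w_\infty=\lambda$. Since $w_n \geq \lambda^{(n)}$, we conclude that $w_n \to \lambda$ locally uniformly.

By Lemma \ref{centers}(i),
\[\lambda_1(z) \, (1-\langle F_\infty(z),F_\infty(z') \rangle) + \langle \nu(z),F_\infty(z') \rangle \geq 0\]
for $z'$ near $z$. Following \cite{Brendle1}, we let $z'$ run along the geodesic through $z$ with direction $e_1$. The left hand side and its first two derivatives vanish at $z$, and its third derivative is $-e_1(\lambda_1)$. Hence $e_1(\lambda)=0$.

Since $Q_\infty$ is constant, the integral curves of $e_1$ are parallel lines $s \mapsto z+sa$, where $|a|=1$. The functions $\lambda$, $\omega$, and $c_\infty$ are constant along these lines. Translation by $sa$ therefore preserves both fundamental forms, so $F_\infty(z+sa) = e^{sR} F_\infty(z)$ for some nonzero $R \in \mathfrak{so}(4)$. It follows that $R \, c_\infty=0$, so $R$ has rank $2$. Thus $F_\infty$ is rotationally symmetric, and each line is mapped onto a circle, with a common least period $s_0$.

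If the maps $f_n$ are injective, Lemma \ref{centers}(ii) shows that $z$ and $z+s_0a$ represent the same point of $X$. Hence $X=\mathcal{C}$, $a=\pm i$, and $s_0 \in 2\pi\mathbb{Z}$. As $2\pi$ is a period, $s_0=2\pi$. Finally, $Q_\infty>0$ because $\partial_\theta$ is the principal direction belonging to $\lambda_1$. \qed \\

\begin{lemma}
\label{umbilic}
Suppose that $Q_\infty=0$, that the maps $f_n$ are injective, and that $\Sigma$ is noncompact. Then $X=\mathcal{C}$. Moreover, along a subsequence, there are numbers $\varepsilon_n>0$ such that $Q_n/\varepsilon_n$ converges locally uniformly to a nonzero constant.
\end{lemma}

\textbf{Proof.}
The image of $F_\infty$ lies in a round sphere $S$ with mean curvature $H$, and $c_\infty$ is constant on $X'$. Logarithmic cutoffs, first at infinity and then at finitely many points of $X \setminus X'$, produce compactly supported functions on $X'$ which equal $1$ on a given compact set and have arbitrarily small Dirichlet energy. So every compact subset of $X'$ lies in a smooth connected domain $\Omega \Subset X'$ with first eigenvalue less than $1$. By Lemma \ref{bounds}(ii), $w_n \to 0$ locally uniformly on $X'$. By Lemma \ref{centers}(ii), the holomorphic map $F_\infty: X \to S$ is injective on $X'$. Hence $X'=X$, and $F_\infty$ identifies $X$ with the complement of one or two points in $S$.

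Put $\varepsilon_n = w_n(0)$, $k_n = H+\varepsilon_n$, $a_n = k_nF_n(0)-\nu_n(0)$, and
\[Z_n = k_n - \langle a_n,F_n \rangle.\]
Then $Z_n(0)=0$, while $Z_n \to 0$ and $\langle a_n,\nu_n \rangle \to -1$ smoothly. By Lemma \ref{centers}(i), we have $Z_n \geq 0$ on any given compact set if $n$ is large. In the metric $g_n$ of $F_n$,
\begin{equation}
\label{hessian}
\nabla^2 Z_n = (k_n-Z_n) \, g_n + \langle a_n,\nu_n \rangle \, h_n.
\end{equation}
The identity $|a_n|^2=1+k_n^2$ gives
\[\langle a_n,\nu_n \rangle = -\sqrt{1+2k_nZ_n-Z_n^2-|\nabla Z_n|^2}.\]
So the trace of \eqref{hessian} can be written as a linear equation
\[\Delta Z_n + \langle Y_n,\nabla Z_n \rangle + V_n Z_n = 2\varepsilon_n,\]
where $Y_n \to 0$ and $V_n \to 2(1+H^2)$ smoothly. The Harnack inequality yields $0 \leq Z_n \leq C\varepsilon_n$ on compact sets. If $\varepsilon_n=0$ for some large $n$, then an open subset of $\Sigma$ is totally umbilic, which is impossible. Thus $\varepsilon_n>0$, and a subsequence of $Z_n/\varepsilon_n$ converges smoothly to a function $\zeta \geq 0$ on $X \subset S$ with
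\[\Delta \zeta + 2(1+H^2) \, \zeta = 2.\]
By \eqref{hessian}, $Q_n/\varepsilon_n$ converges to the holomorphic function $q = 2 \, \nabla^2 \zeta(\partial_z,\partial_z)$. Lemma \ref{bounds}(ii) gives $\varepsilon_n \leq C \sup_\Omega \lambda^{(n)}$ for a fixed domain $\Omega$, so $q \not\equiv 0$.

Let $d$ denote the distance from a point of $S \setminus X$. By adding a suitable first spherical harmonic to $\zeta-(1+H^2)^{-1}$, we obtain a solution of the homogeneous equation which is positive near that point. It is superharmonic there, so its averages over small circles are $O(|\log d|)$. The Harnack inequality and interior estimates now give $|\nabla^2 \zeta| = O(d^{-2} \, |\log d|)$. Hence $q \, dz^2$ has at most a double pole at each point of $S \setminus X$. A nonzero meromorphic quadratic differential on a sphere has at least four poles, counted with multiplicity. Therefore $X=\mathcal{C}$ and $q$ is constant. \qed \\

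\begin{lemma}
\label{gradient}
Suppose that $\Sigma$ is noncompact. There is a constant $\Lambda$ such that $|d(F \circ f)(0)| \leq \Lambda/b$ for every $b>0$ and every injective holomorphic map $f: \{|z|<b\} \to \Sigma$.
\end{lemma}

\textbf{Proof.}
By scaling, we may take $b=2$. Suppose that $|d(F \circ \tilde{f}_n)(0)| \to \infty$ for a sequence of such maps $\tilde{f}_n$. Let $z_n$ maximize $(1-|z|) \, |d(F \circ \tilde{f}_n)(z)|$ over the unit disk, and put $M_n = |d(F \circ \tilde{f}_n)(z_n)|$. The maps $f_n(z) = \tilde{f}_n(z_n+z/M_n)$ are injective on the disks of radius $\frac{1}{2} M_n(1-|z_n|) \to \infty$. They satisfy $|dF_n| \leq 2$ there, and $|dF_n(0)|=1$. We obtain a nonconstant limit with $X=\mathbb{C}$. This is excluded by Lemmas \ref{nonumbilic} and \ref{umbilic}. \qed \\

\textbf{Step 3: The conformal type of an end.} We begin with a spectral analogue of Toponogov's bound for the length of a simple closed geodesic. It is essential only when $H=0$.

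\begin{lemma}
\label{length}
There is a universal constant $L$ with the following property. Let $(D,g_D)$ be a compact connected surface with nonempty boundary, with Gauss curvature $K_D$ and boundary geodesic curvature $\kappa$. If
\begin{equation}
\label{stability}
\int_D (|\nabla \varphi|^2 + K_D \, \varphi^2) + \int_{\partial D} \kappa \, \varphi^2 \geq \int_D \varphi^2
\end{equation}
for all smooth $\varphi$, then $\partial D$ has length at most $L$.
\end{lemma}

\textbf{Proof.}
Taking $\varphi=1$ shows that $D$ is a disk. Let $e^f$ be a first eigenfunction of the quadratic form on the left of \eqref{stability}. Then $K_D-\Delta f \geq 1+|\nabla f|^2$, and the outward normal derivative of $f$ is $-\kappa$. So $\partial D$ is a geodesic of $e^{2f}g_D$. We identify $D$ conformally with the closed upper half of the Riemann sphere, and extend $f$ and $g_D$ by reflection. Then $e^{2f}g_D$ is a $C^2$ metric on the sphere. Its curvature measure $\mu$ has total mass $4\pi$, and
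\begin{equation}
\label{measure}
d\mu \geq (1+|\nabla f|^2) \, dA_{g_D}.
\end{equation}

We first choose a cylindrical coordinate in which $\mu$ does not concentrate too much. Call a subset of the $\xi$-plane \emph{heavy} if its mass is at least $\frac{3\pi}{2}$. No three heavy sets are pairwise disjoint. Among the heavy open disks centered on $\mathbb{R}$, let $D_1$ have least radius, and let $p$ be its center. Among those which are disjoint from $D_1$, let $D_2$ have least radius, and let $q$ be its center; if there is no such disk, put $q=\infty$.

For real $x \neq p,q$, the disk about $x$ of radius $\frac{1}{2} \min \{|x-p|,|x-q|\}$ is not heavy. Otherwise it would be at least as large as $D_1$, and hence disjoint from $D_1$. Then $q$ would be finite, and for the same reason the disk would be disjoint from $D_2$, which is impossible. If $q$ is finite, the set $\{|\xi-p|>2|p-q|\}$ is disjoint from $D_1 \cup D_2$, so it is not heavy either.

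Define $z=t+i\theta \in \mathcal{C}$ by $e^z = (\xi-p)/(\xi-q)$, or by $e^z=\xi-p$ if $q=\infty$. Then $\partial D \setminus \{p,q\}$ consists of the lines $\theta=0$ and $\theta=\pi$. After a real affine change of $\xi$ we have $p=0$ and $q \in \{1,\infty\}$. Hence there is a universal $\delta \in (0,\frac{1}{2})$ such that every disk of radius $\delta$ in $\mathcal{C}$ centered on these lines lies in one of the sets just considered (with $\infty$ added to the last one). Each such disk has mass less than $\frac{3\pi}{2}$.

Write $g_D = e^{2\omega}|dz|^2$ and $v=\omega+f$, so that $-\Delta_0 v = \mu$. A bar will denote the average over $\theta$. We have
\[(v-\bar{v})(z) = -\frac{1}{2\pi} \int_{\mathcal{C}} \log \big | 1-e^{-|t-t'|+i(\theta-\theta')} \big | \, d\mu(z'),\]
since both sides are bounded, have zero averages, and have the same Laplacian. The kernel is bounded above by $\frac{1}{2\pi} \log^+ \frac{1}{|z-z'|} + C$. Let $I$ be an interval of length $\delta$ on one of the two lines, and let $I^*$ be the concentric disk of radius $\delta$. As in \cite{Brezis-Merle}, Jensen's inequality gives
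\[e^{\frac{6}{5}(v-\bar{v})(z)} \leq \frac{C}{\mu(I^*)} \int_{I^*} |z-z'|^{-\frac{9}{10}} \, d\mu(z')\]
for $z \in I$. Hence $\int_I e^{\frac{6}{5}(v-\bar{v})} \, dt \leq C$.

By \eqref{measure}, the Dirichlet energy of $f$ is at most $4\pi$. The Poincar\'e and trace inequalities therefore bound $f-\bar{f}$ in $H^{1/2}(I)$, and the exponential integrability of $H^{1/2}$ functions gives $\int_I e^{6|f-\bar{f}|} \, dt \leq C$. By H\"older's inequality, $\int_I e^{\omega-\bar{\omega}} \, dt \leq C$. The function $y=\bar{v}'$ decreases from $1$ to $-1$, and $\int (\bar{f}')^2 \, dt \leq 2$. So the oscillation of $\bar{\omega}$ on $I$ is bounded. Summing over intervals, we find that
\[\operatorname{length}(\partial D) \leq C \int_{\mathbb{R}} \sigma \, dt, \qquad \sigma = e^{\bar{\omega}}.\]
Finally, averaging \eqref{measure} gives $-y' \geq \sigma^2+(\bar{f}')^2$. Therefore
\[\Big ( \frac{y}{\sigma} \Big )' = \frac{y'-y^2+y\bar{f}'}{\sigma} \leq -\sigma \Big ( 1+\frac{3}{4} \, \frac{y^2}{\sigma^2} \Big ),\]
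and so $\int_{\mathbb{R}} \sigma \, dt \leq \int_{\mathbb{R}} (1+\frac{3}{4}x^2)^{-1} \, dx = 2\pi/\sqrt{3}$. \qed \\

\begin{lemma}
\label{loops}
Every annular end $E$ contains, outside any given compact set, a smooth Jordan curve of length at most $L$ which is not contractible in $E$.
\end{lemma}

\textbf{Proof.}
By smoothing a small multiple of a distance function and modifying it in a thin collar of $\Sigma$, we obtain a smooth proper function $\varrho: N \to [0,\infty)$ with $|\nabla \varrho| \leq 1$ and $\partial_\nu \varrho=0$ along $\Sigma$. Choose regular values $a$ and $b$ such that $a>\max_{\partial E} \varrho$ is large and $b \geq a+\pi$. The corresponding level sets meet $\Sigma$ orthogonally. On $\{a<\varrho<b\}$, define
\[\beta = \frac{2\pi}{b-a} \, \cot \frac{\pi(\varrho-a)}{b-a}.\]
This function tends to $+\infty$ at $\{\varrho=a\}$ and to $-\infty$ at $\{\varrho=b\}$, and it satisfies $\frac{1}{2}\beta^2-|\nabla \beta| \geq -2$.

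We apply the existence theorem for free boundary $\mu$-bubbles (\cite{Chodosh-Li}, Proposition 15, with weight $1$). It provides a smooth compact embedded surface $D \subset \{a<\varrho<b\}$ which separates $\{\varrho \leq a\}$ from $\{\varrho \geq b\}$, meets $\Sigma$ orthogonally along $\partial D = D \cap \Sigma$, and is stable for the functional with prescribed mean curvature $\beta$. Since $N$ has scalar curvature $6$, the stability inequality gives
\[\int_D (|\nabla \varphi|^2+K_D \, \varphi^2) - \int_{\partial D} h(\mathbf{n},\mathbf{n}) \, \varphi^2 \geq \int_D \Big ( 3+\frac{1}{2}\beta^2-|\nabla \beta| \Big ) \varphi^2,\]
where $\mathbf{n}$ is the unit normal of $D$. By orthogonality, $\kappa = 2H-h(\mathbf{n},\mathbf{n}) \geq -h(\mathbf{n},\mathbf{n})$. So each component of $D$ satisfies \eqref{stability}, and each component of $\partial D$ has length at most $L$. The finitely many disjoint Jordan curves in $\partial D \cap E$ separate $\partial E$ from infinity. Hence one of them is not contractible in $E$. \qed \\

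\begin{lemma}
\label{parabolic}
Every annular end $E$ is conformally equivalent to a half-infinite cylinder.
\end{lemma}

\textbf{Proof.}
If not, we may identify $E$ with $\{r_0 \leq |\xi|<1\}$ for some $r_0 \in (0,1)$. By Lemma \ref{loops}, there are smooth Jordan curves $\Gamma_n \subset \{|\xi|>1-\frac{1}{n}\}$ which surround the origin and have length at most $L$ in $\Sigma$. We will show that these curves stay within bounded distance of a compact set, contradicting the completeness of $\Sigma$.

Let $\phi_n$ be a Riemann map of the unit disk onto the inside of $\Gamma_n$ with $\phi_n(0)=0$. It is smooth up to the boundary, and the Schwarz lemma gives $(1-\frac{1}{n}) \, |\xi| \leq |\phi_n(\xi)| \leq |\xi|$. So there is a number $y_0 \in (0,1)$ such that, for large $n$, the map $G_n(x+iy) = F(\phi_n(e^{ix-y}))$ is defined for $0 \leq y \leq 2y_0$. By Lemma \ref{gradient}, $|dG_n| \leq \Lambda/y$ for $0<y \leq y_0$.

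Put $A=\sqrt{1+H^2}$, $\eta=\frac{1}{2A}$, and $\Phi(s) = \log s + A^2s^2$. Fix $\delta \in (0,\eta)$ so small that
\begin{equation}
\label{choice}
\frac{2}{\pi} \, (\Phi(\eta)-\Phi(\delta)) > \Lambda \, \Phi'(\eta).
\end{equation}
Fix an integer $l > \max \{L/\delta,\pi/y_0\}$. For each large $n$, some real interval of length $2\pi/l$ is mapped by $G_n$ to a curve of length at most $\delta$. We rescale the half disk over this interval to $D_+ = \{|z| \leq 1, \, y \geq 0\}$, where now $z=x+iy$, and call the resulting map $G$. The bound $|dG| \leq \Lambda/y$ is unchanged.

Let $d = |G-G(0)|$ be the Euclidean distance in $\mathbb{R}^4$, and let $P$ be the component of $G-G(0)$ normal to the surface in $\mathbb{R}^4$. In the induced metric, $\Delta G$ is normal and has length $2A$. Hence, where $0<d \leq \eta$,
\[\Delta d^2 \geq 4-4Ad \geq 2, \qquad \Delta \log d = \frac{2 \, |P|^2}{d^4} + \frac{\langle P,\Delta G \rangle}{d^2} \geq -\frac{A^2}{2}.\]
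Thus $\Phi(d)$ is subharmonic on $\{d<\eta\}$.

We claim that $d<\eta$ on $D_+$. The harmonic function $\chi = \arg \frac{1+z}{1-z}$ vanishes on $(-1,1)$, equals $\frac{\pi}{2}$ on the semicircle, and satisfies $y \, |\nabla_0 \chi| = \sin \chi$. The compact set $\{d \geq \eta\}$ does not meet $[-1,1]$. If it is nonempty, let $z_0$ minimize $\chi$ on it, and put $\chi_0=\chi(z_0) \in (0,\frac{\pi}{2}]$. The maximum principle on the lens $\{0<\chi<\chi_0\}$ gives
\[\Phi(d) \leq \Phi(\delta) + (\Phi(\eta)-\Phi(\delta)) \, \frac{\chi}{\chi_0},\]
with equality at $z_0$. Comparing normal derivatives at $z_0$, we obtain
\[\Phi'(\eta) \, \frac{\Lambda}{y} \geq (\Phi(\eta)-\Phi(\delta)) \, \frac{\sin \chi_0}{\chi_0 \, y}.\]
This contradicts \eqref{choice}, and proves the claim.

Now fix a cutoff function $0 \leq \varphi \leq 1$ which is supported in $\{|z|<1\}$ and equals $1$ on $\{|z| \leq \frac{3}{4}\}$. Integrating by parts in the induced metric, we find that
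\begin{align*}
2\int_{D_+} \varphi^2 \leq \int_{D_+} \varphi^2 \, \Delta d^2 &\leq 2\eta\delta + 4\eta \int_{D_+} \varphi \, |\nabla \varphi| \\
&\leq 2\eta\delta + \int_{D_+} \varphi^2 + 4\eta^2 \int_{D_+} |\nabla \varphi|^2.
\end{align*}
The last integral is conformally invariant. So the induced area of the rectangle $[-\frac{1}{2},\frac{1}{2}] \times [0,\frac{1}{2}]$ is bounded independently of $n$. By the Cauchy--Schwarz inequality, one of its vertical segments has bounded length. This segment corresponds to a path in $\Sigma$ from $\Gamma_n$ to the compact set $\{r_0 \leq |\xi| \leq e^{-\pi/(2l)}\}$, as required. \qed \\

We can now prove Theorem \ref{main}. Since $\Sigma$ is orientable, it is a sphere, a torus, a plane, or a cylinder. \\

\textbf{Case 1:} Let $\Sigma$ be compact. On a sphere the Hopf differential vanishes, so $F$ is round. On a torus, it lifts to a nonzero constant on $\mathbb{C}$. We apply Lemma \ref{nonumbilic}, taking each $f_n$ to be the universal covering map, and conclude that $F$ is rotationally symmetric. \\

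\textbf{Case 2:} Let $\Sigma$ be noncompact. By Lemma \ref{parabolic}, $\Sigma$ is conformally equivalent to $\mathbb{C}$ or to $\mathcal{C}$. On $\mathbb{C}$, Lemma \ref{gradient} would give $dF=0$. So $\Sigma=\mathcal{C}$, and Lemma \ref{gradient} gives $|dF| \leq \Lambda/\pi$. We may therefore take each $f_n$ to be the identity. As $Q \not\equiv 0$, Lemma \ref{nonumbilic} shows that $F$ is a Delaunay cylinder. Theorem \ref{main} is proved. \\

It remains to justify the statements about Delaunay cylinders made in the introduction. Up to an isometry, such a cylinder has the form
\[F(t,\theta) = \big ( \rho(t) \, e^{i\theta},\sqrt{1-\rho(t)^2} \, e^{i\alpha(t)} \big ) \in \mathbb{C}^2,\]
where $\rho=e^\omega$. Put $T=F_t/\rho$. The unit vector $\mathbf{e}=(e^{i\theta},0) = -F_{\theta\theta}/\rho$ is orthogonal to $F_\theta$, and its components in the frame $(F,\nu,T)$ are $(\rho,\lambda_1\rho,\omega')$. Since $\lambda\rho^2=\tau$, we obtain
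\[(\omega')^2 + \rho^2 + (H\rho+\tau/\rho)^2 = 1.\]
In particular, $\rho<1$. Equation \eqref{gauss} describes motion in a proper, strictly convex potential, and the last identity fixes the energy. So $\omega$ is periodic or constant, and $H$ and $\tau$ determine $F$ up to isometries of $S^3$ and translations in $t$.

Let $\Theta$ be the area form of the second factor of $\mathbb{C}^2$. On the span of $F,\nu,T$ it equals $\pm\det(\mathbf{e},\cdot,\cdot)$. For a suitable choice of orientation, we therefore have
\begin{equation}
\label{area.form}
\Theta(F,T) = \lambda_1\rho, \qquad \Theta(\nu,T) = -\rho.
\end{equation}
The first identity shows that $\alpha'$ is periodic and nowhere zero. Consequently, $(\xi,t) \mapsto (\xi,\sqrt{1-|\xi|^2} \, e^{i\alpha(t)})$ is a complete immersion of $\{|\xi| \leq \rho(t)\}$. Its outward normal is $\nu$, because $\langle \mathbf{e},\nu \rangle>0$. Thus every Delaunay cylinder is a complete Alexandrov immersion.

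\section{Proof of Theorem \ref{ends}}
\label{proof.ends}

Let $E$ be an annular end. By Lemma \ref{parabolic}, we may identify $E$ with $\{t \geq 0\} \subset \mathcal{C}$. By Lemma \ref{gradient}, $|dF|$ is bounded on $E$. Elliptic estimates for \eqref{system} then show that $Q$ is bounded. Since $Q \not\equiv 0$, there are an integer $m \geq 0$ and a complex number $\tau \neq 0$ such that
\[Q(z) = \tau \, e^{-mz} \, (1+O(e^{-t}))\]
as $t \to \infty$. For any sequence $t_n \to \infty$, Step 2 applies to the injective maps $f_n(z)=z+t_n$.

Suppose that $m \geq 1$. Then $Q_\infty=0$ and $Q_n(z)/Q_n(0) \to e^{-mz}$. By Lemma \ref{umbilic}, every limit $F_\infty$ must be constant. Hence $|dF| \to 0$ as $t \to \infty$. We now use a standard argument for harmonic maps on long cylinders (cf. \cite{Parker}). Differentiating \eqref{system} gives
\[|\Delta_0 F_\theta| \leq C \, |dF| \, |\nabla_0 F_\theta| + C \, |dF|^2 \, |F_\theta|.\]
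Let $I(t) = \int_0^{2\pi} |F_\theta|^2 \, d\theta$. Wirtinger's inequality gives $I \leq \int_0^{2\pi} |\nabla_0 F_\theta|^2 \, d\theta$. Therefore
\[I'' = 2\int_0^{2\pi} \big ( |\nabla_0 F_\theta|^2 + \langle F_\theta,\Delta_0 F_\theta \rangle \big ) \, d\theta \geq I\]
for large $t$. As $I$ is bounded, the maximum principle yields $I(t) \leq Ce^{-t}$. Since $|F_t|=|F_\theta|$, some ray $\{\theta=\theta_0\}$ has finite length. This contradicts completeness.

Thus $m=0$ and $Q_\infty=\tau$. Every limit $F_\infty$ is nonconstant, because $2 \, |\partial_z^2 F_\infty| \geq |\tau|$. By Lemma \ref{nonumbilic}, $\tau$ is positive and $F_\infty$ is a Delaunay cylinder with parameter $\tau$. This proves (i).

In the setting of (ii), all ends are annular. By (i), the functions $|\omega|$ and $\lambda$ are bounded on each end. So $\Sigma$ has bounded curvature and linear area growth. The Hopf differential extends to a compact Riemann surface of genus $\mathfrak{g}$, with a pole of order exactly two at each of the $\ell$ punctures. It therefore has $4\mathfrak{g}-4+2\ell$ zeros.

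To rule out $\ell=1$, we use the spherical form of Kusner's balancing formula (cf. \cite{KKS}). Let $\star$ be the Hodge operator on $\Lambda^2\mathbb{R}^4$. The one-form
\[\Xi = F \wedge (F_t \, d\theta - F_\theta \, dt) + H \star (F \wedge dF)\]
does not depend on the choice of conformal coordinate. It is closed, since $F \wedge \Delta_0 F = -2He^{2\omega} \, F \wedge \nu$ and $\star(F_t \wedge F_\theta) = e^{2\omega} \, F \wedge \nu$. If $\ell=1$, each circle $\{t=t_n\}$ in the end bounds a compact part of $\Sigma$, so the integral of $\Xi$ over it vanishes. The same is then true for the circle $\{t=0\}$ on a limiting Delaunay cylinder. On that cylinder, however, $\Xi(\partial_\theta) = \rho \, (F+H\nu) \wedge T$, and \eqref{area.form} gives
\[\Theta \Big ( \int_{\{t=0\}} \Xi \Big ) = 2\pi \, (\lambda_1-H) \, \rho^2 = 2\pi\tau \neq 0.\]
Hence $\ell \geq 2$, and Theorem \ref{ends} is proved.

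\end{document}
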